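\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\can}{\mathfrak{k}}
\newcommand{\red}{HF_{\mathrm{red}}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\cs}{\mathbin{\#}}

\begin{document}

\title[No fillable contact structure of either sign]{Hyperbolic 3-manifolds with no fillable contact structure of either sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many closed hyperbolic 3-manifolds that admit no symplectically fillable contact structure with either orientation. In fact, they embed smoothly in no closed symplectic 4-manifold. They are Dehn fillings of manifolds obtained from punctured torus bundles by surgery on curves in the fibers. The longitudinal fillings are irreducible plumbed 3-manifolds which carry weakly fillable contact structures with both orientations, but strongly fillable ones with neither.
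\end{abstract}

\maketitle

\section{Introduction}

Many 3-manifolds are known to have no symplectically fillable contact structure once an orientation is fixed. The first example was $-P$, where $P$ is the Poincar\'e sphere oriented as a singularity link \cite{Lis}. The Seifert fibered examples were classified in \cite{LL}, and hyperbolic examples were found in \cite{KT} and \cite{LiL}. The usual proof has two steps. One first shows that every filling of $Y$ is negative definite, for instance because $Y$ is an L-space. One then glues on a negative definite manifold bounded by $-Y$ and contradicts Donaldson's theorem.

This method cannot treat both orientations, since it needs $-Y$ to bound a negative definite manifold. Indeed, every Seifert fibered space is Stein fillable with at least one orientation \cite{Gom}. Manifolds for which both orientations fail are known among connected sums. The sum $P\cs -P$ has no tight contact structure at all \cite{EH1}. Daemi, Lidman and Miller Eismeier \cite{DLM} found connected sums of spherical manifolds that embed in no closed symplectic 4-manifold, disproving a conjecture of \cite{EMM}. Their examples are L-spaces that bound no definite manifold. The second property (see also \cite{NST,GL}) can be passed to a hyperbolic manifold by a homology cobordism, but the first cannot in general. This leaves the question of whether every irreducible, or every hyperbolic, 3-manifold has a fillable contact structure with some orientation. As far as we know, it has remained open. We answer it in the negative.

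\begin{thm}\label{hyp}
There are infinitely many closed orientable hyperbolic 3-manifolds that do not embed smoothly in any closed symplectic 4-manifold. These manifolds admit no weakly fillable contact structure with either orientation.
\end{thm}

The second sentence follows from the first, because weak fillings can be capped off \cite{Eli,Etn}.

Our starting point is the work of Simone \cite{Sim} on plumbed 3-manifolds obtained from a torus bundle by surgery on a curve in a fiber. His main tool is a principle going back to \cite{LM} and \cite{Pla}: among the spin$^c$ structures on a Stein cobordism, only the canonical one sees the contact invariant. By twisting the coefficients with the symplectic form, he applies it over any weakly fillable manifold.

\begin{thm}[{\cite[Corollary 1.3]{Sim}}]\label{simone}
Let $J_1,J_2$ be Stein structures on a cobordism whose concave end is a fixed weakly fillable contact manifold. If they induce different spin$^c$ structures, then the two contact structures on the convex end are tight and not isotopic.
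\end{thm}

We perform Simone's surgeries on many curves at once, and we use the principle twice. With twisted coefficients, it distinguishes weakly fillable contact structures. For a strong filling no twisting is needed, and we read the principle backwards: two spin$^c$ structures that untwisted Floer homology cannot tell apart must be equal. This controls the first homology of the filling well enough to apply instanton gauge theory.

Every irreducible 3-manifold with $b_1>0$ has a weakly fillable contact structure with both orientations \cite{Gab,ET,Eli,Etn}. Our second theorem shows that ``weakly'' cannot be replaced by ``strongly'', even if one may choose the orientation.

\begin{thm}\label{plumbed}
There are infinitely many closed irreducible plumbed 3-manifolds $Y$ with $b_1(Y)=1$ such that:
\begin{itemize}
\item each of $Y$ and $-Y$ admits at least $2^{36}$ nonisotopic weakly fillable contact structures;
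\item neither $Y$ nor $-Y$ admits a strongly fillable contact structure.
\end{itemize}
In particular, $Y$ is not diffeomorphic to the boundary of a Stein domain.
\end{thm}

\begin{remark}
The idea of excluding one orientation with instantons and the other with correction terms is taken from \cite{DLM}. What is new here is a version of both obstructions that survives perturbation of the Seifert invariants, and a way of threading the summands into a hyperbolic L-space. We do not decide whether the manifolds of Theorem \ref{hyp} have tight contact structures.
\end{remark}

Section \ref{invt} contains the restrictions on fillings. In Section \ref{words} we set up a calculus for surgeries on curves in the fibers of a punctured torus bundle, and Section \ref{quoted} lists the results we quote. Section \ref{main} proves both theorems, except for the weakly fillable contact structures, which are built in Section \ref{weak}. Three computations are left to the Appendix.

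\section{The Ozsv\'ath--Szab\'o invariants and symplectic fillings}\label{invt}

All manifolds are compact and oriented. Floer homology has untwisted $\Z/2$ coefficients, and $\red$ is the cokernel of $HF^\infty\to HF^+$. An \emph{L-space} is a rational homology sphere with $\red=0$.

\begin{definition}
We write $Y\le Y'$ if there is a cobordism from $Y$ to $Y'$ that consists of $l\ge0$ two-handles and has $b_2^-=l$.
\end{definition}

The attaching circles of such a cobordism are rationally nullhomologous. So gluing it to a manifold with $b^+=0$, along either end, gives a manifold with $b^+=0$. The relation $\le$ is transitive and compatible with connected sums, and $Y\le Y'$ if and only if $-Y'\le -Y$.

We will use the following results of Ozsv\'ath and Szab\'o.
\begin{enumerate}
\item[(F1)] If a cobordism $W$ has $b^+>0$, then $F^\infty_{W,\s}=0$ \cite[Lemma 8.2]{OS3}. If its ends are rational homology spheres and $b_1=b^+=0$, then $F^\infty_{W,\s}$ is an isomorphism for every $\s$ \cite[Section 9]{OS2}.
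\item[(F2)] If $b_1(Y)=1$ and $\mathfrak t$ is torsion, then $HF^\infty(Y,\mathfrak t)$ has dimension one in each degree \cite[Theorem 10.1]{OS1}. If $\mathfrak t$ is not torsion, then $HF^\infty\to HF^+$ is zero.
\item[(F3)] Let $(X,\omega)$ be closed and symplectic, with $b^+>1$ and canonical spin$^c$ structure $\can$. Then $\Phi_{X,\can}=1$, and $\Phi_{X,\can+u}=0$ for every nonzero $u\in H^2(X;\Z)$ with $u\cdot[\omega]=0$ \cite[Theorem 1.1]{OS4}.
\end{enumerate}

The next result is essentially Mukherjee's \cite{Muk}. We include the proof, since we need the statement about $H_1$.

\begin{prop}\label{embed}
If an L-space $Y$ embeds smoothly in a closed symplectic 4-manifold $X$, then $Y$ or $-Y$ bounds a manifold $W$ such that $b^+(W)=0$ and $H_1(Y)\to H_1(W)$ is onto.
\end{prop}

\begin{proof}
No L-space can separate a closed symplectic manifold into two pieces with $b^+>0$. Indeed, $\Phi$ would factor through its reduced Floer homology \cite[Section 8]{OS3}, contradicting (F3).

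Suppose that $Y$ does not separate. Then $b^+(X-Y)=b^+(X)>0$. In the double cover dual to $Y$, tube the two lifts of $Y$ together. The resulting L-space $Y\cs -Y$ separates the cover into pieces with $b^+>0$, which is impossible.

Hence $X=W\cup_YW'$ with $b^+(W')>0$ and $b^+(W)=0$. If $H_1(Y)\to H_1(W)$ is not onto, then $X$ has a connected finite cyclic cover containing at least two disjoint copies of $W'$. The boundary of one copy again gives a forbidden splitting.
\end{proof}

\begin{prop}\label{strong}
Suppose that $b_1(Y)=1$, that $\red(Y)=0$, and that $Y\le Z\cs(S^1\times S^2)$ for a rational homology sphere $Z$. If $W$ is a strong filling of a contact structure on $Y$, then $b^+(W)=0$ and $\Tors H_1(Y)\to\Tors H_1(W)$ is onto.
\end{prop}

\begin{proof}
Choose a symplectic cap $C$ with $b^+(C)\ge2$ \cite{EH2,Eli}, and let $X=C\cup_YW$. View $X$ minus two balls as a cobordism from $S^3$ to $-Y$ to $S^3$. Let $x\in HF^+(-Y)$ be the image of the top generator of $HF^-(S^3)$ under the mixed map of $(C,\can)$. For suitable caps this is the contact invariant \cite{Ghi}.

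Let $t\in H^2(W)$ be a torsion class, possibly zero, with $t|_Y=0$. By the composition law, the coefficient of the bottom generator of $HF^+(S^3)$ in $F^+_{W,\can+t}(x)$ is $\sum\Phi_{X,\can+u}$. The sum is over all $u$ with $u|_W=t$ and $u|_C=0$. A multiple of such a $u$ is dual to a surface in $Y$. Since $\omega$ is exact on $Y$, we get $u\cdot[\omega]=0$. So by (F3),
\begin{equation}\label{select}
\text{this coefficient is $1$ if $t=0$, and $0$ if $t\ne0$.}
\end{equation}
As $\red(-Y)=0$, the class $x$ comes from $HF^\infty(-Y)$. Hence $F^\infty_{W,\can}\neq0$, and $b^+(W)=0$ by (F1). Also $\can|_Y$ is torsion by (F2).

The map $H_1(Y)\to H_1(W)$ is onto. Otherwise $W$ has a connected finite cover bounded by at least two copies of $Y$. Capping all but one of them gives a strong filling with $b^+>0$, which we have just excluded. If $b_1(W)=1$, then the kernel of this surjection is finite, and the proposition follows.

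Suppose that $b_1(W)=0$ and that $\Tors H_1(Y)$ does not generate $H_1(W)$. Then there is a torsion class $t\neq0$ in $H^2(W)$ with $t|_Y=0$. We claim that $F^\infty_{W,\can+t}=F^\infty_{W,\can}$. Since $x$ comes from $HF^\infty$, this will contradict \eqref{select}.

The two maps are $U$-equivariant and have the same degree. By (F2), it suffices to show that $F^\infty_{W,\can+t}\neq0$. Let $V$ be the given cobordism from $Y$ to $Z\cs(S^1\times S^2)$, followed by a 3-handle. Every torsion spin$^c$ structure on $Y$ extends over $V$. The map $H^1(V)\to H^1(Y)$ is onto, so the composition law for $W\cup V$ has a single term. Finally, $W\cup V$ has $b_1=b^+=0$ and boundary $Z$. By (F1) it induces an isomorphism on $HF^\infty$, and this isomorphism factors through $F^\infty_{W,\can+t}$.
\end{proof}

\section{Surgery on curves in the fibers}\label{words}

\begin{lem}\label{mono}
Let $K\subset Y$ be a rationally nullhomologous knot. If the surgery coefficient increases from $r$ to $r'$ along an arc of $\R P^1$ that misses the rational longitude $\lambda$, then $Y_r(K)\le Y_{r'}(K)$. In particular, $S^3\le L\le S^3$ for every lens space $L$.
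\end{lem}

\begin{proof}
Subdivide the arc into edges of the Farey graph. After a change of basis, an edge runs from $\infty$ to an integer $j<\lambda$. It corresponds to a 2-handle of rational self-intersection $j-\lambda<0$. For the last claim, take $K$ to be the unknot.
\end{proof}

Let $\Sigma$ be a torus with one boundary component, and $T^2$ the capped-off torus. We identify nonseparating curves in $\Sigma$ with slopes on $T^2$. The right-handed Dehn twist $t_c$ acts on $H_1(\Sigma)$ as $I+E_c$, where $E_c$ has rank one and square zero. Put $h=(t_at_b)^3$, where $a$ and $b$ meet once. Then $h$ acts on $T^2$ as $-I$, and $h^2=t_{\partial\Sigma}$.

A \emph{word} is an expression $w=t_{c_1}^{\rho_1}\cdots t_{c_l}^{\rho_l}$ with $\rho_i\in\Q\cup\{\infty\}$. Place the curves $c_i$ on successive pages of $\Sigma\times S^1$. Perform $(-1/\rho_i)$-surgery on each, relative to the page framing, and call the result $X(w)$. A letter with integer exponent amounts to regluing a page by that power of a twist.

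Let $Y_s(w)$ be the Dehn filling of $X(w)$ with slope $s$, where $\infty=\{pt\}\times S^1$ and $0=\partial\Sigma$. Thus $Y_s(w)$ is $s$-surgery on a nullhomologous knot in $Y_\infty(w)$. It is unchanged by cyclic permutation of $w$, and $Y_1(hw)=Y_\infty(h^{-1}w)$.

We may also perform the surgeries of a word $v$ in $T^2\times[0,1]$, and then fill the two ends along slopes $c$ and $c'$. We call the result $M(c\,|\,v\,|\,c')$. If $v$ is empty or $v=h$, and $c\ne c'$, then it is a lens space (possibly $S^3$). Let $L_s$ be $s$-surgery on the unknot.

\begin{lem}\label{cut}
We have
\[
Y_s(v\,t_c^\infty)=M(c\,|\,v\,|\,c)\cs L_s,\qquad
M(c\,|\,v\,t_d^\infty v'\,|\,c')=M(c\,|\,v\,|\,d)\cs M(d\,|\,v'\,|\,c').
\]
\end{lem}

\begin{proof}
Surgery on a curve in a torus with the surface framing has the following effect. One cuts along the torus, fills both sides along the curve, and takes the connected sum along balls in the two solid tori. This gives the second formula, and also $Y_0(vt_c^\infty)=M(c\,|\,v\,|\,c)\cs(S^1\times S^2)$.

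In $X(vt_c^\infty)$, the surgery compresses a page to a disk. Hence $X(vt_c^\infty)=M'\cs(S^1\times D^2)$ for a closed manifold $M'$, where the solid torus has meridian $\partial\Sigma$. Comparing the $0$-fillings gives $M'=M(c\,|\,v\,|\,c)$.
\end{proof}

Write $\rho_i=p_i/q_i$ in lowest terms with $q_i\ge0$, and set
\[
\delta(w)=2\prod_iq_i-\operatorname{tr}\prod_i(q_iI+p_iE_{c_i}).
\]

\begin{lem}\label{order}
$H_1(Y_\infty(w))$ is finite if and only if $\delta(w)\neq0$, and then its order is $|\delta(w)|$.
\end{lem}

\begin{proof}
The group has a square presentation matrix whose determinant is linear in each pair $(p_i,q_i)$. The same is true of $\delta$. When all $q_i=1$, both equal $\pm\det(w_*-I)$. So they agree up to sign.
\end{proof}

Now let a single exponent vary, and suppose that $\delta$ does not vanish identically. Then $\delta$ vanishes at exactly one value of the exponent. For every $s$, this value is the rational longitude of the corresponding curve in $Y_s$, since it is where $b_1$ jumps. By Lemma \ref{mono},
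\begin{equation}\label{incr}
\text{$Y_s(w)$ increases when one exponent increases through values with $\delta\neq0$.}
\end{equation}

Call $w$ \emph{good} if $Y_\infty(w)$ and $Y_1(w)$ are L-spaces. Recall the following consequence of the surgery triangle \cite[Section 2]{OS5}. If two slopes at distance one give L-spaces, then so does every slope in the arc between them that misses the rational longitude. The next lemma is modeled on the induction in \cite{Bal}.

\begin{lem}\label{insert}
If $w$ is good and $M(c\,|\,w\,|\,c)$ is an L-space, then there is a sign $\epsilon$ such that $w\,t_c^\rho$ is good whenever $\epsilon\rho>0$.
\end{lem}

\begin{proof}
Let $s=1$ or $\infty$. The exponents $\rho=0$ and $\rho=\infty$ correspond to slopes at distance one. Both give L-spaces, by Lemma \ref{cut}. The rational longitude is a finite nonzero exponent $\rho_0$, which does not depend on $s$. Take $\epsilon$ opposite to the sign of $\rho_0$.
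\end{proof}

\begin{lem}\label{fillings}
If $w$ is good, then $Y_s(w)$ is an L-space for all $s\ge1$. Moreover, $b_1(Y_0(w))=1$ and $\red(Y_0(w))=0$.
\end{lem}

\begin{proof}
The first claim follows from the fact recalled above. We have $H_1(Y_0)=\Z\oplus H_1(Y_\infty)$, so $Y_0$ has $|\delta(w)|$ torsion spin$^c$ structures. By (F2), each contributes at least $2$ to $\dim\widehat{HF}(Y_0)$, with equality only if its reduced Floer homology vanishes. The triangle for the slopes $\infty,0,1$ gives $\dim\widehat{HF}(Y_0)\le2|\delta(w)|$. So equality holds in each torsion spin$^c$ structure, and the others have no Floer homology.
\end{proof}

\section{Results on L-spaces and definite 4-manifolds}\label{quoted}

\begin{thm}[\cite{RR}, \cite{HRW}]\label{glue}
Let $Y$ be the union of two rational homology solid tori along their boundary. Suppose that every slope lies in the interior of the set of L-space filling slopes of at least one of them. Then $Y$ is an L-space.
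\end{thm}

Let $N(x,y)$ be the Seifert fibered space with unnormalized invariants $\frac12,-x,-y$. It is surgery on a $0$-framed unknot and three meridians with coefficients $-2,1/x,1/y$. In normalized notation,
\[
N(x,y)=M(-2;\tfrac12,1-x,1-y),\qquad -N(x,y)=M(-1;\tfrac12,x,y).
\]
We only consider $\frac13\le x<\frac12$ and $\frac15\le y<\frac12$. Here the Euler number $\frac12-x-y$ is negative. So Lemma \ref{mono} gives
\begin{equation}\label{seif}
N(x',y')\le N(x,y)\quad\text{whenever } x\le x'\text{ and } y\le y'.
\end{equation}
Four of these manifolds will serve as bounds:
\[
P=N(\tfrac13,\tfrac15),\qquad A=N(\tfrac25,\tfrac29),\qquad R=N(\tfrac13,\tfrac13),\qquad B=N(\tfrac25,\tfrac25).
\]
The manifolds $P$ and $R$ bound the negative definite $E_8$ and $E_6$ plumbings. Thus $R$ is the quotient of $S^3$ by a group of order $24$, and $H_1(R)=\Z/3$.

\begin{thm}[\cite{LS}, using \cite{JN,Nai}]\label{seifL}
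Let $1>r_1\ge r_2\ge r_3>0$. A rational homology sphere $M(-1;r_1,r_2,r_3)$ is an L-space unless there are integers $0<a<l$ with $r_1<a/l<1-r_2$ and $r_3<1/l$.
\end{thm}

No fraction in $(\frac12,\frac23)$ has denominator at most $4$. Hence $\pm N(x,y)$ is an L-space throughout the open region $\frac13<x<\frac12$, $\frac15<y<\frac12$.

\begin{thm}[{\cite[Theorem 9.6]{OS2}, \cite{Elk}}]\label{elkies}
If $P$ bounds a negative definite manifold, then the negative of its intersection form is $\Z^a\oplus\Lambda_0$, where $\Lambda_0$ has rank at most $23$ and no vectors of norm one.
\end{thm}

Indeed, $d(P)=2$, so a form of rank $n$ has no characteristic vector of norm less than $n-8$. Elkies's theorem on such unimodular lattices gives the conclusion.

Finally, we need the obstruction of Fintushel--Stern \cite{FS} and Furuta \cite{Fur}. We use it in the form given for manifolds with boundary by Hedden and Kirk \cite[Section 2]{HK}. Suppose that $\partial X$ is a union of spherical space forms $S^3/\Gamma_i$. A class $e\in H^2(X;\Z)$ determines a line bundle $\mathcal L_e$ on the orbifold obtained by coning off $\partial X$. Let $\operatorname{Ind}(e)$ be the virtual dimension of the moduli space of $SO(3)$ instantons on $\mathcal L_e\oplus\R$.

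\begin{thm}\label{instanton}
Let $X$ be connected, with $b^+(X)=0$ and $H^1(X;\Z/2)=0$. Suppose that $\operatorname{Ind}(e)=1$ and $0<-e^2<4/|\Gamma_i|$ for all $i$. Then there is a class $e'\neq\pm e$ in $H^2(X;\Z)$ such that $e'^2=e^2$ and, on each boundary component, $e'$ restricts to $\pm e$.
\end{thm}

The energy bound excludes bubbling, so the moduli space is a compact 1-manifold whose endpoints are the reducible connections. The class $e$ gives one endpoint, and $e'$ comes from another.

\section{Proof of Theorems \ref{hyp} and \ref{plumbed}}\label{main}

\subsection{Constructing $Y_s$}
Let $k=35$ and $m=k+1$. Put
\[
N_1=N(\tfrac38,\tfrac3{14}),\qquad N_2=\dots=N_m=-N(\tfrac38,\tfrac38).
\]
Note that $\frac13<\frac38<\frac25$ and $\frac15<\frac3{14}<\frac29$. Fix a slope $c_0$.

\begin{lem}\label{block}
For any slope $c$ and any $j$, there are slopes $f,c'_+,c'_-\notin\{c,c_0\}$, with $c'_\pm\ne f$, such that $M(c\,|\,t_f^{\pm1/2}\,|\,c'_\pm)=N_j$. Small changes of the two end slopes give small changes of the parameters $(x,y)$ of $N_j$.
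\end{lem}

\begin{proof}
Take a basis $f,g$ of $H_1(T^2)$, and let $c$ and $c'$ be the slopes of $g+uf$ and $g+u'f$, with $u,u'\in\Q$. Then $M(c\,|\,t_f^{\pm1/2}\,|\,c')$ is Seifert fibered with fiber $f$. Its unnormalized invariants are $\pm\frac12$, $u$ and $-u'$, up to an overall sign in the last two. Choose $u$ so that the second invariant agrees with that of $N_j$. For each sign, then choose $u'$ so that the Euler number agrees with that of $N_j$. Since $x+y\notin\Z$, we have $u\neq u'$.

Now apply an element of $SL_2(\Z)$ taking the first slope to the given $c$. Follow it by a power of $t_c$ that moves $f,c'_+,c'_-$ off $c_0$.
\end{proof}

Apply the lemma repeatedly. For each sequence of signs $\epsilon_1,\dots,\epsilon_m$, we obtain slopes $f_1,c_1,\dots,f_m,c_m$, all different from $c_0$, with
\[
M(c_{j-1}\,|\,t_{f_j}^{\epsilon_j/2}\,|\,c_j)=N_j .
\]
Here $f_j$ depends only on $\epsilon_1,\dots,\epsilon_{j-1}$, and $c_j$ only on $\epsilon_1,\dots,\epsilon_j$. For $n>0$ and further signs $\sigma_0,\dots,\sigma_m$, define
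\begin{equation}\label{w}
w=h\;t_{c_0}^{2\sigma_0n}\;t_{f_1}^{\epsilon_1/2}\,t_{c_1}^{2\sigma_1n}\cdots t_{f_m}^{\epsilon_m/2}\,t_{c_m}^{2\sigma_mn}.
\end{equation}
Only finitely many slopes occur, over all choices of signs. So below, ``$n$ large'' does not depend on the signs.

\begin{prop}\label{good}
For $n$ large, the signs can be chosen so that $w$ is good.
\end{prop}

\begin{proof}
The word $h\,t_{c_0}^{2n}$ is good, since the open books with monodromy $h^{\pm1}t_{c_0}^{2n}$ are L-spaces \cite[Theorem 4.1]{Bal}. We append the remaining letters one at a time, letting Lemma \ref{insert} choose the sign of each exponent. We must check that if $v$ is the word built so far and $c$ is the slope of the next letter, then $M(c\,|\,v\,|\,c)$ is an L-space.

This manifold has the form
\[
M(b_0\,|\,v_1\,t_{b_1}^{\pm2n}\,v_2\cdots t_{b_{l-1}}^{\pm2n}\,v_l\,|\,b_l).
\]
Each block $M(b_{i-1}\,|\,v_i\,|\,b_i)$ is either one of the $N_j$ or a lens space given by two distinct slopes. By Theorem \ref{seifL} and Lemma \ref{block}, there are open intervals $I_i\ni b_i$ such that every block remains an L-space when its end slopes vary in these intervals. The intervals do not depend on $n$. For $n$ large, $I_i\cup t_{b_i}^{\pm2n}(I_i)=\R P^1$.

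We show by induction on $i$ that $M(b_0\,|\,v_1t_{b_1}^{\pm2n}\cdots v_i\,|\,b)$ is an L-space for all $b\in I_i$. For $i=1$ this is the choice of $I_1$. For $i+1$, the manifold is the union of two pieces glued by $t_{b_i}^{\pm2n}$, and every slope in $I_i$ is an L-space slope of both pieces. So Theorem \ref{glue} applies.
\end{proof}

\begin{prop}\label{hyperbolic}
For $n$ large, the interior of $X(w)$ is hyperbolic, and $Y_0(w)$ is an irreducible plumbed manifold.
\end{prop}

\begin{proof}
Cut $X(w)$ along $m$ pages into pieces $G_1,\dots,G_m$, where $G_j$ is $\Sigma\times I$ surgered along $f_j$. The integer letters are absorbed into the gluing maps. In $Y_0(w)$, each $G_j$ closes up to a Seifert fibered space over the annulus with one singular fiber. This proves the second claim.

Since $f_j$ is a core of the handlebody $\Sigma\times I$, the piece $G_j$ is a handlebody. Also $G_j=(\Pi\times I)\cup V$, where $\Pi$ is the pair of pants complementary to a neighborhood of $f_j$, and $V$ is a solid torus. The two parts meet in two vertical annuli, each of which winds twice around $V$. Hence the pages are incompressible, and $X(w)$ is irreducible and Haken. If $X(w)$ were Seifert fibered, the pages would be horizontal and $G_j$ would be a product. This is not so, since $H_1(G_j,\Sigma\times\{0\})=\Z/2$.

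Let $F$ be an incompressible torus meeting the pages minimally. It cannot lie in a handlebody, so it is cut into essential annuli. Isotope one such annulus $F_0\subset G_j$ to meet the two vertical annuli minimally. If it met them in arcs, it would meet $V$ in a disk whose boundary crosses the vertical annuli only twice. A meridian disk crosses them four times, so this disk would be boundary parallel and the arcs could be removed. Hence $\partial F_0$ misses $f_j$. It follows that either both curves of $\partial F_0$ have slope $f_j$, or $F_0$ is parallel to $\partial\Sigma\times I$.

Consider the page between $G_j$ and the next piece. Seen from $G_j$, the surgery slope of the next piece tends to $c_j\ne f_j$ as $n\to\infty$. So for $n$ large, no curve in this page has both slopes, and the first alternative never occurs. Thus $F$ is boundary parallel, and Thurston's hyperbolization theorem \cite{Thu} applies.
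\end{proof}

The next proposition traps every filling of $X(w)$ between two connected sums.

\begin{prop}\label{trap}
Let $\Omega=S^1\times S^2$ if $s=0$, and $\Omega=S^3$ otherwise. For $n$ large and all $s$,
\[
A\cs k(-R)\cs\Omega\ \le\ Y_s(w)\ \le\ P\cs k(-B)\cs\Omega .
\]
Moreover, $|\delta(w)|\to\infty$ as $n\to\infty$.
\end{prop}

\begin{proof}
Consider one of the letters $t_c^{2\sigma n}$ of \eqref{w}, and choose a curve $d$ meeting $c$ once. The letter is the first member of two families:
\[
\text{(a)}\quad t_c^{\sigma\tau},\ \ 2n\le\tau\le\infty;\qquad\qquad
\text{(b)}\quad t_c^{\sigma n}\,t_d^{-\sigma\tau}\,t_c^{\sigma n},\ \ 0\le\tau\le\infty.
\]
The variable exponent increases in one family and decreases in the other. Write $\tau=p/q$ with $p,q\ge0$. In a basis where $E_c=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and $E_d=\left(\begin{smallmatrix}0&0\\-1&0\end{smallmatrix}\right)$, the two families contribute to $\delta$ the matrices
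\[
\begin{pmatrix}q&\sigma p\\0&q\end{pmatrix}\qquad\text{and}\qquad
\begin{pmatrix}q+np&\sigma(2nq+n^2p)\\ \sigma p&q+np\end{pmatrix}.
\]
Each has the form $\kappa\,(\sigma E_c+O(1/n))$ with $\kappa>0$ and $\kappa\ge nq$, uniformly in $\tau$.

Let $w'$ be obtained from $w$ by replacing each of these $m+1$ letters with any member of its two families. Let $w^\infty$ be obtained by replacing each with $t_{c_j}^\infty$. The estimate gives
\[
\delta(w')\big/(\kappa_0\cdots\kappa_m)=\pm\delta(w^\infty)+O(1/n).
\]
By Lemma \ref{cut}, $Y_\infty(w^\infty)=N_1\cs\cdots\cs N_m\cs M(c_m\,|\,h\,|\,c_0)$. This is a rational homology sphere, so $\delta(w^\infty)\neq0$. Therefore $\delta(w')\neq0$ for all $w'$ once $n$ is large. Taking $w'=w$ also gives $|\delta(w)|\to\infty$.

Now move the letters, one at a time, to the end $\tau=\infty$ of the family in which the exponent increases. By \eqref{incr} and Lemma \ref{cut}, we obtain
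\[
Y_s(w)\le N_1^+\cs\cdots\cs N_m^+\cs L^+\cs L_s .
\]
Here $L^+$ is a lens space. The manifold $N_j^+$ is the block $N_j$ with each end slope $c$ either unchanged, in case (a), or replaced by $t_c^{\pm n}(d)$, in case (b). Using the other families gives a lower bound of the same form, with blocks $N_j^-$.

Since $t_c^{\pm n}(d)\to c$, the parameters of $N_j^\pm$ converge to those of $N_j$. So for $n$ large, \eqref{seif} gives
\[
A\le N_1^\pm\le P,\qquad -R\le N_j^\pm\le -B\quad(j\ge2).
\]
Lens space summands may be dropped, by Lemma \ref{mono}.
\end{proof}

For the rest of this section, $n$ is large and $Y=Y_s(w)$.

\subsection{The upper bound}

\begin{prop}\label{upper}
$Y$ does not bound a manifold $W$ with $b^+(W)=0$.
\end{prop}

\begin{proof}
Suppose that it does. Glue to $W$ the cobordism from $Y$ to $P\cs k(-B)\cs\Omega$. Attach 3-handles so that the boundary becomes $P$ together with $k$ copies of $-B$. Close each copy of $-B$ with the negative definite plumbing bounded by $B$. The result is negative definite and has boundary $P$. By Theorem \ref{elkies}, its lattice is $\Z^a\oplus\Lambda_0$ with $\operatorname{rank}\Lambda_0\le23$. This lattice contains $k=35$ mutually orthogonal copies of the lattice of the plumbing, which contradicts Lemma \ref{bessel} in the Appendix.
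\end{proof}

\subsection{The lower bound}

\begin{prop}\label{lower}
$-Y$ does not bound a manifold $W$ such that $b^+(W)=0$ and $\Tors H_1(Y)\to\Tors H_1(W)$ is onto.
\end{prop}

\begin{proof}
Suppose that it does. Surger $W$ along loops that form a basis for a complement of the torsion in $H_1(W)$. This does not change $b^+$. So we may assume that $H_1(W)$ is generated by $\Tors H_1(Y)$.

Let $Z=A\cs k(-R)$, and let $C$ be the cobordism from $Z\cs\Omega$ to $Y$. It consists of 2-handles, so $H_1(Y)\to H_1(C)$ is onto. Hence $H_1(C\cup W)$ is generated by $\Tors H_1(Y)$. The handles are attached along torsion classes, so $\Tors H_1(C)$ is the image of $H_1(Z)$. Thus $H_1(C\cup W)$ is generated by $H_1(Z)$.

Attach 3-handles to $C\cup W$ to obtain a manifold $X_0$ whose boundary is $-A$ together with $k$ copies of $R$. Let $D$ be the manifold of Lemma \ref{disk}, and put $X=D\cup_AX_0$. Then $X$ is negative definite. Its boundary consists of the copies of $R$ and three lens spaces of orders $2,5,9$. Since $H_1(D)=0$, the group $H_1(X)$ is generated by the copies of $H_1(R)=\Z/3$. It follows that $H^1(X;\Z/2)=0$, and that a torsion class in $H^2(X)$ which vanishes on every copy of $R$ is zero.

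Let $g$ be the generator of $H^2(D)$ from Lemma \ref{disk}. Let $e\in H^2(X)$ restrict to $11g$ on $D$ and to zero on $X_0$. Then $\operatorname{Ind}(e)=1$ by Lemma \ref{disk}, and
\[
-e^2=\tfrac{11}{90}<\tfrac4{24}<\tfrac49 .
\]
So Theorem \ref{instanton} provides a class $e'\neq\pm e$. Write $e'|_D=jg$. Then
\[
-\frac{j^2}{990}+(e'|_{X_0})^2=-\frac{121}{990},
\]
and hence $|j|\le11$. Restricting to the lens spaces gives $j\equiv\pm11$ modulo each of $2$, $5$ and $9$. The conditions modulo $2$ and $9$ leave $|j|=7$ or $11$, and the condition modulo $5$ excludes $7$. Thus $j=\pm11$ and $e'|_{X_0}$ is torsion. For one choice of sign, $e'\mp e$ is then a torsion class that vanishes on every copy of $R$. So $e'=\pm e$, a contradiction.
\end{proof}

\subsection{The conclusion}
For $n$ large, choose $w$ good as in Proposition \ref{good}.

\begin{proof}[Proof of Theorem \ref{hyp}]
For integers $s\ge1$, the manifold $Y_s(w)$ is an L-space by Lemma \ref{fillings}. It is hyperbolic for all large $s$, by Proposition \ref{hyperbolic} and the hyperbolic Dehn surgery theorem \cite{Thu}. These manifolds are pairwise distinct, since $|H_1|=s\,|\delta(w)|$. If one of them embedded in a closed symplectic 4-manifold, then Proposition \ref{embed} would contradict Proposition \ref{upper} or Proposition \ref{lower}.
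\end{proof}

\begin{proof}[Proof of Theorem \ref{plumbed}]
Let $Y=Y_0(w)$. It is an irreducible plumbed manifold with $b_1=1$ and $\red=0$, by Proposition \ref{hyperbolic} and Lemma \ref{fillings}. Since $|\Tors H_1(Y)|=|\delta(w)|\to\infty$, we obtain infinitely many manifolds as $n$ varies. By Proposition \ref{trap}, both $Y$ and $-Y$ satisfy the hypotheses of Proposition \ref{strong}. So a strong filling of $Y$ would contradict Proposition \ref{upper}, and a strong filling of $-Y$ would contradict Proposition \ref{lower}. The weakly fillable contact structures are given by Proposition \ref{weakprop} below.
\end{proof}

\section{Some explicit weakly fillable contact structures on $\pm Y_0$}\label{weak}

The construction in this section is that of \cite[Section 5.3]{Sim}, applied to $m$ curves.

\begin{prop}\label{weakprop}
For $n$ large, each of $\pm Y_0(w)$ admits at least $2^m$ nonisotopic weakly fillable contact structures.
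\end{prop}

\begin{proof}
Reversing the orientation negates all exponents and reverses the word, so the same argument applies to both orientations. Write each letter $t_f^{-1/2}$ as $t_f^{-1}t_f^{1/2}$, and then delete all letters $t_{f_j}^{1/2}$. The remaining word defines a torus bundle $C$. The manifold $Y_0(w)$ is obtained from $C$ by $(-2)$-surgery on the curves $f_1,\dots,f_m$, which lie in distinct fibers.

After the deletion, each block $N_j$ becomes a lens space. It is not $S^1\times S^2$, because $x+y\notin\Z$. So the estimate in the proof of Proposition \ref{trap} shows that $b_1(C)=1$ for $n$ large. In particular, the curves $f_j$ are rationally nullhomologous in $C$.

Give $C$ a contact structure $\ker(\sin\varphi(z)\,d\theta_1+\cos\varphi(z)\,d\theta_2)$ with $\varphi'>0$. Choose it so that $\varphi$ increases by more than $\pi$ across a layer around each $f_j$, the layers being disjoint. This contact structure is weakly fillable \cite{DG}. The $j$th layer contains a fiber foliated by Legendrian curves of slope $f_j$, and their contact framing is the fiber framing.

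Stabilize one such curve in each layer, with either sign, and attach Stein 2-handles. This gives $2^m$ Stein structures on one cobordism from $C$ to $Y_0(w)$. The resulting contact structures are weakly fillable, since Legendrian surgery preserves weak fillability \cite{DG}. The difference of two of the Chern classes is represented by a cocycle whose value on each handle is the difference of the rotation numbers (\cite[Proposition 2.3]{Gom}, \cite[Lemma 3.1]{Sim}). The attaching circles are rationally nullhomologous, so a nonzero such cocycle is nonzero in cohomology. Theorem \ref{simone} now shows that the contact structures are pairwise nonisotopic.
\end{proof}

\section{Appendix}

The manifold $B=M(-2;\frac12,\frac35,\frac35)$ bounds the negative definite star-shaped plumbing with central weight $-2$ and legs $(-2)$, $(-2,-3)$, $(-2,-3)$. Let $\Lambda_B$ be its lattice, with the sign reversed. Call the central vertex $v$, its neighbors $u_1,u_2,u_3$, and the two vertices of norm three $z_2,z_3$, where $z_i$ is adjacent to $u_i$. The first lemma is a special case of an obstruction in \cite{LL}.

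\begin{lem}\label{noembed}
$\Lambda_B$ does not embed in any $\Z^a$.
\end{lem}

\begin{proof}
Suppose that it does. Each of $v,u_1,u_2,u_3$ has two nonzero coordinates, and each $u_i$ shares exactly one of them with $v$. So some $u_i$ and $u_j$, with $i<j$, share a coordinate. Being orthogonal, they have the same support, and thus $u_i\equiv u_j \pmod 2$. But $z_j\cdot u_j$ is odd and $z_j\cdot u_i=0$.
\end{proof}

\begin{lem}\label{bessel}
Suppose that $\Lambda_0$ is a positive definite integral lattice of rank at most $23$ with no vectors of norm one. If $\Z^a\oplus\Lambda_0$ contains $k$ mutually orthogonal copies of $\Lambda_B$, then $k\le34$.
\end{lem}

\begin{proof}
Let $\pi$ be the projection to $\Lambda_0$. By Lemma \ref{noembed}, the $i$th copy has a vertex $y_i$ with $\pi y_i\neq0$. Then $|\pi y_i|^2\ge2$ and $|y_i|^2\le3$. The vectors $y_i/|y_i|$ are orthonormal, so
\[
\frac{2k}{3}\le\sum_i\frac{|\pi y_i|^2}{|y_i|^2}\le\operatorname{tr}\pi\le23.\qedhere
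\]
\end{proof}

The manifold $A$ is the unit circle bundle of a holomorphic orbifold line bundle $\nu$ over the sphere $S=S^2(2,5,9)$, with
\[
\deg\nu=-2+\tfrac12+\tfrac35+\tfrac79=-\tfrac{11}{90}.
\]
Let $\overline D$ be the disk bundle, and let $D$ be the complement in $\overline D$ of open cones around its three singular points.

\begin{lem}\label{disk}
The manifold $D$ is negative definite, $H_1(D)=0$, and $H^2(D)\cong\Z$. A generator $g$ has $g^2=-1/990$ and restricts to a generator on each boundary component, and $11g$ vanishes on $A$.

Let $X=D\cup_AX_0$ have $b_1=b^+=0$ and boundary a union of spherical space forms. If $e\in H^2(X)$ equals $11g$ on $D$ and zero on $X_0$, then $\operatorname{Ind}(e)=1$.
\end{lem}

\begin{proof}
The group $\pi_1(D)$ is the $(2,5,9)$ triangle group, which is perfect. Also $b_2(D)=1$, and the zero section has negative square. Hence $H^2(D)\cong\Z$. It surjects onto $H^2(\partial D)$, with kernel the image of $H_2(D)$. Since $|H_1(A)|=11$, the group $H^2(\partial D)$ has order $11\cdot2\cdot5\cdot9=990$. Thus $g^2=-1/990$. The line bundle $\mathcal O(S)$ is trivial away from the zero section $S$ and has $c_1^2=-11/90$. So its Chern class is $\pm11g$.

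The trivial $SO(3)$ bundle has virtual dimension $-3(1-b_1+b^+)=-3$. By excision, the difference $\operatorname{Ind}(e)-(-3)$ may be computed in any closed orbifold containing $\overline D$. We use the K\"ahler orbifold $\mathbb P(\nu\oplus\mathcal O)$. There the difference is
\[
-2\bigl(\chi(\mathcal O(S))+\chi(\mathcal O(-S))-2\chi(\mathcal O)\bigr)=-2\bigl(\chi(S;\nu)-\chi(S;\mathcal O)\bigr).
\]
Orbifold Riemann--Roch on $S$ gives $\chi(S;\nu)=-2+1$ and $\chi(S;\mathcal O)=1$. So the difference is $4$, and $\operatorname{Ind}(e)=1$. This agrees with the formula of Neumann and Zagier \cite{NZ} for Seifert homology spheres.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bal} J. Baldwin, \emph{Heegaard Floer homology and genus one, one-boundary component open books}, J. Topol. 1 (2008).
\bibitem{DLM} A. Daemi, T. Lidman and M. Miller Eismeier, \emph{3-manifolds without any embedding in symplectic 4-manifolds}, Geom. Topol. 28 (2024).
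\bibitem{DG} F. Ding and H. Geiges, \emph{Symplectic fillability of tight contact structures on torus bundles}, Algebr. Geom. Topol. 1 (2001).
\bibitem{Eli} Y. Eliashberg, \emph{A few remarks about symplectic filling}, Geom. Topol. 8 (2004).
\bibitem{ET} Y. Eliashberg and W. Thurston, \emph{Confoliations}, Amer. Math. Soc., 1998.
\bibitem{Elk} N. Elkies, \emph{Lattices and codes with long shadows}, Math. Res. Lett. 2 (1995).
\bibitem{Etn} J. Etnyre, \emph{On symplectic fillings}, Algebr. Geom. Topol. 4 (2004).
\bibitem{EH1} J. Etnyre and K. Honda, \emph{On the nonexistence of tight contact structures}, Ann. of Math. 153 (2001).
\bibitem{EH2} J. Etnyre and K. Honda, \emph{On symplectic cobordisms}, Math. Ann. 323 (2002).
\bibitem{EMM} J. Etnyre, H. Min and A. Mukherjee, \emph{On 3-manifolds that are boundaries of exotic 4-manifolds}, Trans. Amer. Math. Soc. 375 (2022).
\bibitem{FS} R. Fintushel and R. Stern, \emph{Pseudofree orbifolds}, Ann. of Math. 122 (1985).
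\bibitem{Fur} M. Furuta, \emph{Homology cobordism group of homology 3-spheres}, Invent. Math. 100 (1990).
\bibitem{Gab} D. Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983).
\bibitem{Ghi} P. Ghiggini, \emph{Ozsv\'ath--Szab\'o invariants and fillability of contact structures}, Math. Z. 253 (2006).
\bibitem{GL} M. Golla and K. Larson, \emph{3-manifolds that bound no definite 4-manifolds}, Math. Res. Lett. 30 (2023).
\bibitem{Gom} R. Gompf, \emph{Handlebody construction of Stein surfaces}, Ann. of Math. 148 (1998).
\bibitem{HRW} J. Hanselman, J. Rasmussen and L. Watson, \emph{Bordered Floer homology for manifolds with torus boundary via immersed curves}, J. Amer. Math. Soc. 37 (2024).
\bibitem{HK} M. Hedden and P. Kirk, \emph{Chern--Simons invariants, $SO(3)$ instantons, and $\Z/2$ homology cobordism}, in Chern--Simons gauge theory: 20 years after, Amer. Math. Soc., 2011.
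\bibitem{JN} M. Jankins and W. Neumann, \emph{Rotation numbers of products of circle homeomorphisms}, Math. Ann. 271 (1985).
\bibitem{KT} A. Kaloti and B. Tosun, \emph{Hyperbolic rational homology spheres not admitting fillable contact structures}, Math. Res. Lett. 24 (2017).
\bibitem{LL} A. Lecuona and P. Lisca, \emph{Stein fillable Seifert fibered 3-manifolds}, Algebr. Geom. Topol. 11 (2011).
\bibitem{LiL} Y. Li and Y. Liu, \emph{Hyperbolic 3-manifolds admitting no fillable contact structures}, Proc. Amer. Math. Soc. 147 (2019).
\bibitem{Lis} P. Lisca, \emph{Symplectic fillings and positive scalar curvature}, Geom. Topol. 2 (1998).
\bibitem{LM} P. Lisca and G. Mati\'c, \emph{Tight contact structures and Seiberg--Witten invariants}, Invent. Math. 129 (1997).
\bibitem{LS} P. Lisca and A. Stipsicz, \emph{Ozsv\'ath--Szab\'o invariants and tight contact 3-manifolds, III}, J. Symplectic Geom. 5 (2007).
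\bibitem{Muk} A. Mukherjee, \emph{A note on embeddings of 3-manifolds in symplectic 4-manifolds}, arXiv preprint, 2020.
\bibitem{Nai} R. Naimi, \emph{Foliations transverse to fibers of Seifert manifolds}, Comment. Math. Helv. 69 (1994).
\bibitem{NZ} W. Neumann and D. Zagier, \emph{A note on an invariant of Fintushel and Stern}, Lecture Notes in Math. 1167, Springer, 1985.
\bibitem{NST} Y. Nozaki, K. Sato and M. Taniguchi, \emph{Filtered instanton Floer homology and the homology cobordism group}, J. Eur. Math. Soc. 26 (2024).
\bibitem{OS1} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and three-manifold invariants: properties and applications}, Ann. of Math. 159 (2004).
\bibitem{OS2} P. Ozsv\'ath and Z. Szab\'o, \emph{Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary}, Adv. Math. 173 (2003).
\bibitem{OS3} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic triangles and invariants for smooth four-manifolds}, Adv. Math. 202 (2006).
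\bibitem{OS4} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic triangle invariants and symplectic four-manifolds}, Duke Math. J. 121 (2004).
\bibitem{OS5} P. Ozsv\'ath and Z. Szab\'o, \emph{On knot Floer homology and lens space surgeries}, Topology 44 (2005).
\bibitem{Pla} O. Plamenevskaya, \emph{Contact structures with distinct Heegaard Floer invariants}, Math. Res. Lett. 11 (2004).
\bibitem{RR} J. Rasmussen and S. Rasmussen, \emph{Floer simple manifolds and L-space intervals}, Adv. Math. 322 (2017).
\bibitem{Sim} J. Simone, \emph{Tight contact structures on some plumbed 3-manifolds}, arXiv:1710.06702.
\bibitem{Thu} W. Thurston, \emph{Three-dimensional manifolds, Kleinian groups and hyperbolic geometry}, Bull. Amer. Math. Soc. 6 (1982).

\end{thebibliography}

\end{document}
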